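# Overturning of stably stratified Boussinesq fluid at large Rayleigh number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a stably stratified fluid at rest, disturbed by internal waves that tilt the density gradient by a small angle $\varepsilon$, and by noise smaller than any prescribed power of $\varepsilon$. Fouxon and Leshansky predicted, by a linear argument, that this fluid is unstable when $\varepsilon\gg \mathrm{Ra}^{-1/2}$. We prove for the full nonlinear equations, at any fixed Prandtl number, that $\mathrm{Ra}^{-1/2}$ is the sharp threshold for overturning. If $\varepsilon$ exceeds it by any power of $\mathrm{Ra}$, a suitable noise reverses the vertical density gradient. Below it, the gradient stays of order $\varepsilon$. Overturning of a finite fraction of the fluid has a second sharp threshold, $\mathrm{Ra}^{-1/4}$. Between the two, the largest tilt that can be sustained in the bulk is $\varepsilon^2\mathrm{Ra}^{1/2+o(1)}$. The proof constructs a finite cascade of resonant waves that carries energy to small scales and concentrates it in thin layers.

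## I. Introduction

The energy of a free disturbance of stable stratification always decays. The density gradient has no such protection. A weak disturbance can move its energy to small scales, where it tilts the gradient strongly and may reverse it. The question is how large the disturbance must be when viscosity $\nu$ and diffusivity $\kappa$ are small.

Fouxon and Leshansky [1] considered flows that are smooth below a scale $l_d$. With $\boldsymbol\gamma$ denoting minus the normalized density gradient, they argued that small-scale perturbations grow when

$$L/l_d\ll \mathrm{Fl},\qquad L=(\nu\kappa/g\gamma)^{1/4},\qquad \mathrm{Fl}=(1-\gamma_z/\gamma)^{1/4}. \tag{1}$$

They inferred that stratified fluid at rest becomes unstable at large $\mathrm{Ra}=(l_d/L)^4$. They left open what the fluid then does, and whether nonlinearity stops the growth while it is still weak. Their argument is linear and holds $\boldsymbol\gamma$ fixed during the growth. For a freely evolving small tilt $\varepsilon$ this is not self-consistent. The tilt oscillates at a frequency of order $N=\sqrt{g\gamma}$, while the predicted growth rate is only $N\varepsilon/2$.

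An oscillating tilt has its own instability, the parametric subharmonic one [2,3]. Majda and Shefter found it, together with overturning, in flows with spatially uniform gradients [4]. Successions of such instabilities are seen in experiments [5]. Spectral instability of a small inviscid plane wave was proved in [6]. The closest rigorous result known to us is that of Bianchini, Franzoi and Maspero [7]. They treat a plane wave maintained by forcing, with $\nu=\kappa$ a small multiple of its amplitude, and prove that arbitrarily small perturbations reach a small fixed size in the energy norm. This does not decide whether the fluid overturns. The usual estimate for overturning is that the buoyancy Reynolds number $\mathrm{Re}\,\mathrm{Fr}^2$ exceed one [8], which here means $L/l_d\ll\mathrm{Fl}^3$.

In this work we settle the nonlinear problem at the level of exponents. Condition (1) is necessary and sufficient for overturning somewhere in the fluid to be possible. The condition $L/l_d\ll \mathrm{Fl}^2$ plays the same role for overturning in the bulk. Between the two we find the level at which nonlinearity stops the growth in the bulk. In particular, overturning can occur at $\mathrm{Re}\,\mathrm{Fr}^2\to0$.

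Several ingredients come from earlier work. Amplifying a tiny seed by the preceding scale, and putting the error into a smooth force, is the strategy of Córdoba and Martínez-Zoroa and its successors [9,10]; see also the model in [11]. High-order approximations of instabilities go back to Grenier [12], and Lagrangian variables for internal waves were used by Olbers [13]. A thin packet that draws energy from a pump passing through it is the principle of plasma amplifiers [14].

Our results concern disturbances of the state of rest in an unbounded fluid, not the general turbulent backgrounds also discussed in [1]. The noise that causes overturning is specially chosen, so the thresholds are those of the worst case.

## II. Disturbances of the fluid at rest

In this Section we state the results. We measure length in units of $l_d$ and time in units of $1/N$. The velocity and buoyancy perturbations $U=(u,b)$ obey

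$$\partial_tu+u\cdot\nabla u=-\nabla p+b\hat z+\nu\nabla^2u+F_u,\qquad \nabla\cdot u=0,$$
$$\partial_tb+u\cdot\nabla b+u_z=\kappa\nabla^2b+F_b, \tag{2}$$

where $F=(F_u,F_b)$ is the noise. In these units $\boldsymbol\gamma=\hat z+\nabla b$ and $\mathrm{Ra}=1/\nu\kappa$. We let $\nu\to0$ with $\nu/\kappa$ fixed.

For a wave vector $k$ in the $(x,z)$ plane with polar angle $\alpha$, put $\omega(k)=|\cos\alpha|$ and $\hat n=(-\sin\alpha,\cos\alpha)$. A plane internal wave is

$$(u,b)=a\,(-\mathrm i\omega\hat n,\,-\hat n_z)\,e^{\mathrm i(k\cdot x-\omega t)}+\text{c.c.}$$

Let $W$ be a fixed nonzero finite sum of such waves at $t=0$. We assume that $W$ is *nonresonant*, which means the following:

- Its frequencies lie in $(0,1)$ and are rationally independent.
- Let $k(m)$ and $\sigma(m)$ be the combinations of its wave vectors and frequencies with integer coefficients $m$. Then $k(m)\neq0$ and $|\sigma(m)|\ne\omega(k(m))$, unless $m$ is zero or plus or minus a basis vector.

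Every single oblique wave is nonresonant, and so is almost every finite sum. Indeed, fix directions with rationally independent cosines. Then $\sigma(m)$ does not depend on the lengths of the wave vectors, while $\omega(k(m))^2$ is a nonconstant rational function of them when $m$ has two or more nonzero entries.

For an almost periodic field $f=\sum\hat f_ke^{\mathrm ik\cdot x}$ write $|f|_s=\sum|k|^s|\hat f_k|$ and $|f|_{(M)}=|f|_0+|f|_M$. Fix any $M\ge2$. A *disturbance of size* $\varepsilon$ is a smooth solution of Eqs. (2) in two or three dimensions, on a time interval $[0,T]$ with $T\le\nu^{-2}$. We require that $u,b,p$ have all these norms finite and that

$$|U(0)-\varepsilon W|_{(M)}\le\varepsilon^{3/2},\qquad \int_0^T|F|_{(M)}\,dt\le\varepsilon^M. \tag{3}$$

We write $\varepsilon=\nu^q$ with $q>0$. Since $L/l_d\sim\nu^{1/2}$ and $\mathrm{Fl}\sim\varepsilon^{1/2}$, condition (1) corresponds to $q<1$.

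**Theorem.** Fix $W$, $M$, $q$, the Prandtl number and a small $\delta>0$. The following hold for all small enough $\nu$, with $C$ independent of $\nu$.

**(A)** If $q>1$, every disturbance obeys $|\nabla b|\le C\varepsilon$ at all points and times.

**(B)** If $q<1$, some disturbance has $\gamma_z<-1/\delta$ at some point, at a time not exceeding $C\varepsilon^{-1}\ln\mathrm{Ra}$.

**(C)** For every disturbance and every $G>0$, the volume fraction $\Phi_G(t)$ in which $|\nabla b|\ge G$ obeys $\int\Phi_G\,dt\le C\varepsilon^2/(\nu G^2)$. In particular, for $q>1/2$ the time integral of the overturned fraction tends to zero.

**(D)** If $q<1/2$, some disturbance has $\gamma_z<0$ in a fraction at least $1/2-\delta$ of the fluid, throughout a time interval whose length tends to infinity.

**(E)** If $1/2\le q<1$, there are a disturbance and a number $G\ge\nu^\delta\varepsilon^2/\nu$ such that $|\partial_xb|\ge G$ in a fraction at least $1-\delta$ of the fluid, throughout a time $1/G$.

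The time $1/G$ in (E) is the turnover time of a gradient $G$. By (C), a gradient that fills the bulk for that long obeys $G\le C\varepsilon^2/\nu$. Thus (E) is sharp.

Below, constants in $O$, $\lesssim$ and $\asymp$ do not depend on $\nu$. The notation $f\ll g$ means $|f|\le\nu^cg$ for some $c>0$ and all small $\nu$. It therefore absorbs any power of $\Lambda=\ln(1/\nu)$.

## III. Limits on the growth of the gradient

In this Section we prove (A) and (C). With angular brackets denoting the spatial mean,

$$\tfrac12\tfrac{d}{dt}\langle|U|^2\rangle+\nu\langle|\nabla u|^2\rangle+\kappa\langle|\nabla b|^2\rangle=\langle F\cdot U\rangle .$$

Together with Eq. (3) this gives $\langle|U|^2\rangle\le C\varepsilon^2$, and then $\kappa\int\langle|\nabla b|^2\rangle dt\le C\varepsilon^2$. Chebyshev's inequality gives (C). Overturning requires $|\nabla b|\ge1$.

For (A) we adapt the estimate of Lei and Lin [15]. The linear coupling between $u$ and $b$ is skew-Hermitian for each $k$. With $\nu'=\min(\nu,\kappa)$ it follows that

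$$\tfrac{d}{dt}|\hat U_k|+\nu'|k|^2|\hat U_k|\le|k|\sum_{k'}|\hat U_{k'}||\hat U_{k-k'}|+|\hat F_k|. \tag{4}$$

Put $h=\nu^{1/2}$ and $I_s=\sum(|k|+h)^s|\hat U_k|$. Using $|k|^2\ge(|k|+h)^2/2-h^2$ and $I_0^2\le I_{-1}I_1$, we find

$$\dot I_{-1}+(\nu'/2-I_{-1})I_1\le\nu'h^2I_{-1}+|F|_0/h .$$

Here $\nu'h^2T\le1$. For $q>1$, both $I_{-1}(0)$ and $\int|F|_0dt/h$ are $O(\varepsilon)$, which is much less than $\nu'$. By continuity, $\sup I_{-1}+\nu'\int I_1dt\le C\varepsilon$, and hence $\int|U|_0^2dt\le C\varepsilon^2/\nu'$.

Now multiply Eq. (4) by $|k|$ and sum. The nonlinear term is at most $4|U|_0|U|_2\le\nu'|U|_3+4|U|_0^2|U|_1/\nu'$. Thus

$$\tfrac{d}{dt}|U|_1\le4|U|_0^2|U|_1/\nu'+|F|_1 .$$

Gronwall's inequality gives $|U|_1\le C\varepsilon$, which proves (A).

The rest of the paper constructs the disturbances in (B), (D) and (E). They are two-dimensional, so they also solve the three-dimensional equations.

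## IV. Interaction of waves in Lagrangian variables

Large waves sweep small ones, and this would dominate an Eulerian expansion. We remove the sweeping by using particle labels $y=(y_1,y_2)$, with the second coordinate vertical.

Let $X=y+\xi$ be the particle's position and $y_2+\beta$ its total buoyancy, so that $b=\beta-\xi_2$. Put $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. When $J=\{X_1,X_2\}=1$, the Eulerian Laplacian is $\mathcal Df=\sum_i\{X_i,\{X_i,f\}\}$. The momentum equation says that

$$Q=\ddot\xi-\nu\mathcal D\dot\xi-b\hat z$$

is an Eulerian gradient, that is, $\sum_i\{Q_i,X_i\}=0$. Without noise, Eqs. (2) become

$$\nabla\cdot\xi=-\{\xi_1,\xi_2\},\qquad \dot\beta=\kappa\mathcal D(\beta-\xi_2),$$
$$\operatorname{curl}\ddot\xi+\partial_1(\xi_2-\beta)=-\sum_i\{\ddot\xi_i,\xi_i\}+\{\beta,\xi_2\}+\nu\sum_i\{\mathcal D\dot\xi_i,X_i\}. \tag{5}$$

Every term has zero mean, so we take $\xi$ and $\beta$ with zero mean.

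Write a Fourier coefficient of $\xi$ as $\chi\hat n+\pi k/|k|$. Dividing the divergence and curl equations by $\mathrm i|k|$ gives

$$\pi=\mathcal N_1,\qquad \dot\beta=\mathcal N_2,\qquad \ddot\chi+\omega^2\chi+\cos\alpha\,(\pi\sin\alpha-\beta)=\mathcal N_3, \tag{6}$$

where the $\mathcal N_i$ come from the right-hand sides of Eqs. (5).

Consider two free waves with $\chi$-amplitudes $a',a''$, wave vectors $k',k''$ and signed frequencies $\Omega',\Omega''$. At $k=k'+k''$ they produce

$$\{\xi_1,\xi_2\}=-|k'||k''|\sin^2(\alpha''-\alpha')\,a'a'',$$
$$\sum_i\{\ddot\xi_i,\xi_i\}=\tfrac12|k'||k''|\sin^2(\alpha''-\alpha')(\sin2\alpha'+\sin2\alpha'')\,a'a''.$$

We used $\Omega'^2-\Omega''^2=\sin(\alpha'+\alpha'')\sin(\alpha''-\alpha')$.

Let the wave at $k$ obey $\dot a=-\mathrm i\Omega a+V$. Then $\ddot a+\omega^2a=(\partial_t-\mathrm i\Omega)V$, and Eqs. (6) give, at quadratic order,

$$V=-\frac{2\Gamma\,a'a''}{\Omega+\Omega'+\Omega''},\qquad \Gamma=\frac{(k'\times k'')^2}{4|k||k'||k''|}\,(\sin2\alpha+\sin2\alpha'+\sin2\alpha''). \tag{7}$$

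The coefficient $\Gamma$ is symmetric in the three waves and is bounded by a constant times the smallest of their wave numbers.

## V. The chain of resonances

### Wave vectors

Choose one wave of $\varepsilon W$ and call its wave vector $k_0$. By reflections and a translation we may assume that $0<\alpha_0<\pi/2$ and that its amplitude is $\rho_0>0$.

Given large numbers $K_1\ll K_2\ll\cdots$, define

$$k_j=\tfrac12k_{j-1}+h_j,\qquad k_j'=\tfrac12k_{j-1}-h_j,\qquad |h_j|=K_j|k_{j-1}|.$$

We choose the direction of $h_j$ in the first quadrant so that $\omega(k_j)+\omega(k_j')=\omega(k_{j-1})$. Since $\omega$ is even, the left side is $2\omega(h_j)+O(K_j^{-2})$, so such a direction exists by continuity.

The frequencies $\omega_j=\omega(k_j)=\cos\alpha_j$ tend to $2^{-j}\omega_0$. Consecutive wave vectors therefore make a finite angle. Because $\nabla\omega(h)$ is perpendicular to $h$,

$$d_j\equiv\omega_j-\tfrac12\omega_{j-1}=\tfrac12k_{j-1}\cdot\nabla\omega(h_j)+O(K_j^{-3}),\qquad |d_j|\asymp1/K_j .$$

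At step $j$ the *pump* $k_{j-1}$, of amplitude $\rho_{j-1}$, will amplify the pair $k_j,k_j'$ to amplitude $\rho_j$. By Eq. (7) the growth rate is, to leading order,

$$\lambda_j=\frac{\rho_{j-1}|k_{j-1}|}{2\omega_{j-1}}\sin^2(\alpha_j-\alpha_{j-1})\,(2\sin2\alpha_j+\sin2\alpha_{j-1})\asymp\rho_{j-1}|k_{j-1}|. \tag{8}$$

### Amplitudes

We first choose exponents according to the statement being proved.

- For (B) with $q\ge1/2$, take $1<\mu<2$ and $2q/(2+\mu)<q_1<1/2$, which is possible because $q<1$. Then take $0<q_2<\min[\,q_1-2(q-q_1)/\mu,\ (1-2q_1)/5\,]$.
- For (D), and for (B) with $q<1/2$, take $q_1=q$ and $0<q_2<\min[\,q,\ (1-2q)/5\,]$.
- For (E), take $q_1=q$ and $q_2=2q-1+\delta/2<q$.

Next fix a sufficiently small $\tau>0$. Put $\bar\rho_j=\max_{i\le j}\rho_i$ and $\eta_j=\bar\rho_j|k_j|$. For all steps but the last, put $K_j=\nu^{-\tau(2-1/j)}$. There are three kinds of step.

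1. *Concentrating steps*, $1\le j\le n_0$. These occur only in the first case; otherwise $n_0=0$. We put $\rho_j=K_j^\mu\rho_{j-1}$ and $R_j=\lceil K_j^{1+3\mu/2}\rceil$. The index $n_0$ is the first with $\rho_{n_0}\ge\nu^{q_1}$.
2. *Transferring steps*, $n_0<j\le n$. We put $\rho_j=K_j^{-\tau/2}\rho_{j-1}$ and $R_j=1$. The index $n$ is the first with $\eta_n\ge\nu^{q_2}$.
3. *The last step*, omitted for (E). We put $K_{n+1}=\eta_n^{-3}$, $\rho_{n+1}=H/|k_{n+1}|$ and $R_{n+1}=1$, where $H$ is a large constant. For this step we define $\eta_{n+1}=\eta_n$.

The number of steps is bounded independently of $\nu$.

In a concentrating step the pair becomes stronger than its pump. This is possible because it is confined to layers that fill a fraction of order $1/R_j$ of space, and the pump passes through them.

The layers have the phase $\vartheta_j=\zeta_j\cdot y-\varpi_jt$. We take $|\zeta_j|=\rho_{j-1}|k_{j-1}|^2$ and choose the direction so that

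$$\zeta_j\cdot\nabla\omega(k_j)=\zeta_j\cdot\nabla\omega(k_j')\equiv\varpi_j. \tag{9}$$

The two group velocities are nearly opposite and perpendicular to $h_j$. Hence $\zeta_j$ is asymptotically parallel to $h_j$.

Put $D=K_n^2$ and $\zeta_*=\rho_{n_0}|k_{n_0}|^2$, with $\zeta_*=0$ if $n_0=0$. We will use the inequalities

$$\rho_j^2\ll R_j\rho_{j-1}^2,\qquad R_j|\zeta_j|\ll\rho_j|k_j|^2\ \ (j\le n_0),\qquad (\eta_n+\zeta_*)D\ll1, \tag{10}$$

$$(\nu|k_j|^2+\eta_j^2D+\zeta_*\bar\rho_j)\,\bar\rho_j+|k_{j-2}|\bar\rho_{j-1}^2\ll\lambda_j\rho_{j-1}. \tag{11}$$

The last term on the left of Eq. (11) is absent for $j=1$.

To check them, note that for $j\le n_0$ the first two follow from $2\mu<1+3\mu/2<2+\mu$. For $j>n_0$ the first follows from $\rho_j\ll\rho_{j-1}$.

The quantities $D$, $\bar\rho_j/\rho_{j-1}$ and $\eta_j/\lambda_j$ are at most $\nu^{-C\tau}$, with an absolute constant $C$. Also $\eta_n\le\nu^{q_2-C\tau}$ and

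$$\zeta_*\le\nu^{q_1-2(q-q_1)/\mu-C\tau}\le\nu^{q_2}.$$

This proves the third inequality, and it controls the terms with $\eta_j^2D$ and $\zeta_*$ in Eq. (11).

For the viscous term, $\nu|k_j|^2/\lambda_j$ is at most $\nu^{-C\tau}$ times

$$\nu^{1-q},\qquad \nu^{1+q_2-2q_1},\qquad \nu^{1-2q_1-5q_2}$$

in the three kinds of step respectively. Each exponent is positive whenever that kind of step occurs.

In particular $|k_j|\le\nu^{-1/2}$. The total decrease of amplitude in the transferring steps therefore obeys

$$(\bar\rho_j/\rho_j)^2\lesssim\nu^{-\tau/2}\ll K_j,\qquad 1\le j\le n.$$

This controls the last term in Eq. (11).

### Divisors

Consider the lattice generated by the waves of $W$ and by $k_1,\dots,k_{n+1}$. Let $e_j$ be the basis vector corresponding to $k_j$. A lattice point $m$, called a *carrier*, has wave vector $k(m)$ and frequency $\sigma(m)$, both linear in $m$. Its *level* is the largest $j\ge1$ with $m_j\neq0$, or zero if there is none.

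For odd $p$ define

$$m(j,p)=\tfrac12e_{j-1}+p\,(e_j-\tfrac12e_{j-1}).$$

The values $p=\pm1$ give the pair $k_j,k_j'$. We single out two sets:

- $\mathcal W$ consists of the basis vectors of level zero, the $m(j,\pm1)$ with $j\le n$, and all the $m(n+1,p)$.
- $\mathcal Z$ consists of the points $p(e_{n+1}-\frac12e_n)$ with $p$ even, including zero.

**Lemma 1.** For $m$ in any fixed bounded set:

(i) $|\sigma(m)|\gtrsim1/K_n$, unless $m\in\mathcal Z$.

(ii) $\big||\sigma(m)|-\omega(k(m))\big|\gtrsim1/K_n$, unless $m=0$ or $m\in\pm\mathcal W$.

For the nonzero exceptional $m$, the corresponding quantity is $O(1/K_{n+1})$.

*Proof.* Put $\mu_i=\sum_{j\ge i}2^{i-j}m_j$. Then

$$\sigma(m)=\sigma_*+\sum_{i\ge1}\mu_id_i,$$

where $\sigma_*$ is $\mu_0\omega_0$ plus the contribution of the other waves of $W$.

The $\mu_i$ belong to $2^{-n-1}\mathbb Z$, the frequencies of $W$ are rationally independent, and $1\gg|d_1|\gg|d_2|\gg\cdots$. Hence a carrier of level at most $j$, with $j\ge1$, has $|\sigma(m)|\gtrsim1/K_{j-1}$ unless it is a multiple of $e_j-\frac12e_{j-1}$. Here $K_0=1$. Taking $j=n+1$ gives (i).

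At level zero, (ii) is the nonresonance assumption. At level $j\ge1$ we have $\omega(k(m))=\omega_j+O(1/K_j)$, and we may assume $\sigma(m)\ge0$. Applying the preceding observation to $m-e_j$ proves (ii) unless $m=m(j,p)$. In that case $k(m)=p\,(h_j+k_{j-1}/2p)$, so

$$\sigma(m)-\omega(k(m))=(p-1/p)\,d_j+O(K_j^{-2}).$$

This is exactly zero for $p=\pm1$, and has size $1/K_j$ otherwise. ∎

Including the layers, a *mode* is $\mathbf m=(m,r)$ with $r\in\mathbb Z^{n_0}$. Its wave vector is $k(m)+\sum r_j\zeta_j$. Put $|r|_*=\sum|r_j|/R_j$.

Only modes with $|r|_*\lesssim\Lambda^{n+3}$ will occur. By Eq. (10), the shift $\sum r_j\zeta_j$ is then at most $\zeta_*$ and is dominated by its last nonzero term. In particular, modes with $m=0$ and $r\ne0$ have $\omega\asymp1$ and $|k|\gtrsim\varepsilon$.

## VI. Equations for the amplitudes

In this Section we reduce Eqs. (5) to finitely many ordinary differential equations, with an error as small as we wish.

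Fix a large integer $P$. A nonzero mode is *active* if

$$m\in\pm\mathcal W\cup\mathcal Z,\qquad |r|_*\le\Lambda^{n+3},\qquad |m_{n+1}|\le P.$$

For $m\in\pm\mathcal W$ its amplitude is $a_{\mathbf m}=\chi_{\mathbf m}$ and its free frequency is $\Omega_{\mathbf m}=\pm\omega$. For $m\in\mathcal Z$ we put $a_{\mathbf m}=\beta_{\mathbf m}$ and $\Omega_{\mathbf m}=0$. Reality means $a_{-\mathbf m}=-\bar a_{\mathbf m}$ in the first case and $a_{-\mathbf m}=\bar a_{\mathbf m}$ in the second.

We seek $Y=(\pi,\beta,\chi)$ and the evolution of the amplitudes in the form

$$Y_{\mathbf m}=\sum_{s=0}^PY^{(s)}_{\mathbf m}(a),\qquad \dot a_{\mathbf m}=-\mathrm i\Omega_{\mathbf m}a_{\mathbf m}+\sum_{s=1}^PV^{(s)}_{\mathbf m}(a). \tag{12}$$

These are polynomials. The *order* $s$ of a term is its degree minus one, plus the number of factors $\nu$ or $\kappa$. A monomial contributes only to the mode that is the sum of its indices. At order zero, $\chi=a$ for waves, while $\beta=a$ and $\chi=a/\cos\alpha$ for $m\in\mathcal Z$.

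At order $s$ we solve Eqs. (6) monomial by monomial. The right-hand sides involve only lower orders. Let $\Sigma$ be the sum of the free frequencies in the monomial, so that $\Sigma=\sigma(m)+O(\zeta_*+1/K_{n+1})$. The first equation gives $\pi^{(s)}$. For the other two there are three cases.

- If $m\notin\pm\mathcal W\cup\mathcal Z$, we find $\beta^{(s)}$ and $\chi^{(s)}$ by dividing by $\Sigma$ and by $\omega^2-\Sigma^2$. By Lemma 1 this costs a factor $O(D)$ in total.
- For an active wave we put $\chi^{(s)}=0$. We find $\beta^{(s)}$ and $V^{(s)}$ by dividing by $\Sigma$ and by $\Sigma+\Omega$. Both have size one.
- For an active mode with $m\in\mathcal Z$ we put $\beta^{(s)}=0$. The second equation gives $V^{(s)}$. The third gives $\chi^{(s)}$ after division by $\omega^2-\Sigma^2\asymp1$.

The remaining modes are those removed by the two cutoffs. We set them to zero and leave their equations unsatisfied.

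The same polynomials serve for all steps. During step $j$ no amplitude of level above $j$ is present, so only modes of level at most $j$ enter. For that step we write $\eta=\eta_j$ and use the weights

$$w_m=\bar\rho_j\ \ (\text{level}\le n),\qquad w_m=\rho_{n+1}\eta^{|m_{n+1}|-1}\ \ (\text{level } n+1).$$

**Lemma 2.** Let $0\le j\le n+1$, and express the polynomials in the variables $a_{\mathbf m}/w_m$. The coefficients of $Y^{(s)}_{\mathbf m}/w_m$ are $O((\eta D)^s)$. Those of $V^{(s)}_{\mathbf m}/w_m$ are $O(\eta(\eta D)^{s-1})$.

*Proof.* A bracket of two modes, divided by $|k|=|k'+k''|$, has the weighted size

$$\frac{|k'\times k''|}{|k|}\,\frac{w'w''}{w}\lesssim\eta. \tag{13}$$

If one of the inputs has level at most $n$, this follows from $|k'\times k''|\le|k|\min(|k'|,|k''|)$.

If both inputs have level $n+1$, the bound improves to $O(\eta^2)$. For an output of lower level, the left side is

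$$O(|k_{n+1}|\rho_{n+1}^2/\bar\rho_n)=O\big(1/(K_{n+1}\eta)\big).$$

For an output of level $n+1$, the same bound follows from $|k'\times k''|\lesssim|k_{n+1}||k_n|$ and $w'w''/w\le\rho_{n+1}/\eta$.

Inside $\mathcal D$, a derivative costs $O(|k_j|)$ and a bracket with $\xi$ costs $O(|k_j|\eta)$. Also $\nu|k_j|^2\lesssim\eta$. Thus each bracket of unknowns and each viscous factor in Eqs. (6) brings a factor $\eta$.

Every source term at order $s$ contains such a factor, or contains a lower $V^{(s')}$ arising from a time derivative. By induction it is $O(\eta(\eta D)^{s-1})$. The number of terms contributing to one monomial is bounded in terms of $P$, because each splitting of the monomial fixes all intermediate modes. The divisors listed above complete the proof. ∎

We need $V^{(1)}$ more precisely. It consists of four kinds of term:

1. Diagonal viscous terms $O(\nu|k_j|^2)a_{\mathbf m}$.
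2. Quadratic terms with one input of carrier zero. Their unweighted coefficients are $O(\zeta_*)$.
3. Quadratic terms in which all three modes have level $n+1$. Their weighted coefficients are $O(\eta^2)$.
4. The triads $m(i,p)+m(i,-p)=e_{i-1}$, with the coefficients (7). These are $O(|k_{i-1}|)$.

There are no others. Indeed, the equation for $\beta$ has no inviscid nonlinear term. In any remaining triple, two carriers have the top level $i$, and the definition of $\mathcal W$ forces the third to be $\pm e_{i-1}$.

## VII. One step of the cascade

### Envelopes and norms

For each active carrier define the envelope

$$A_m(\vartheta,t)=\sum_ra_{(m,r)}\,e^{\mathrm i(\sigma(m)+r\cdot\varpi)t}\,e^{\mathrm ir\cdot\vartheta}.$$

In terms of envelopes, the nonlinear terms of Eq. (12) have no explicit time dependence. The frequency $\Omega_{\mathbf m}$ is replaced by the detuning

$$\Delta_{\mathbf m}=\Omega_{\mathbf m}-\sigma(m)-r\cdot\varpi.$$

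During step $j$, the level-$j$ waves have $|\Delta|\ll\lambda_j$. The pump has

$$|\Delta|\ll\lambda_j\quad(r_j=0),\qquad |\Delta|\gtrsim|r_j|\lambda_j\quad(r_j\ne0), \tag{14}$$

where we put $r_j=0$ if $j>n_0$.

To see this, note that a layer index $i<j$ contributes $O(\Lambda^{n+3}R_i|\zeta_i|/|k_i|)$. By Eq. (10) this is $\ll\rho_i|k_i|\lesssim\lambda_j$.

For level-$j$ waves, the term linear in $r_j$ cancels by Eq. (9), and the quadratic term is $O(\eta^2)$. The last step adds $O(1/K_{n+1})=O(\eta^3)$. For the pump, $\zeta_j$ makes a finite angle with $k_{j-1}$. The linear term therefore has size $|r_j||\zeta_j|/|k_{j-1}|\asymp|r_j|\lambda_j$, and it dominates the quadratic one.

We use two norms of the Fourier coefficients $A_r$ of an envelope:

$$\|A\|_j=\sum_re^{|r|_*/\Lambda^j}|A_r|,\qquad \|A\|_j'=R_j\sup_{r_j}\sum_{r_i,\ i\ne j}e^{|r|_*/\Lambda^j}|A_r| .$$

For $j>n_0$ they coincide. They satisfy

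$$\|AB\|_j\le\|A\|_j\|B\|_j,\qquad \|AB\|_j'\le\|A\|_j'\|B\|_j .$$

The same bounds hold, up to a constant, for multilinear sums with bounded coefficients. For envelopes obeying the cutoff, $\|A\|_j\lesssim\Lambda^{n+3}\|A\|'_j$.

### The inductive statement

Fix a large $S$. Put $t_0=0$ and $t_j=t_{j-1}+S\Lambda/\lambda_j$. Let

$$E_j=\frac1{2R_j+1}\sum_{|r|\le R_j}e^{\mathrm ir\vartheta_j}\quad(j\le n_0),\qquad E_j=1\quad(j>n_0).$$

Define the profiles

$$\phi_0=1,\qquad \phi_j=E_j\,e^{S\Lambda(\phi_{j-1}-1)}.$$

Each $\phi_j$ is real and has nonnegative Fourier coefficients with sum one.

If $\|\phi_{j-1}\|_{j-1}\le C$, Jensen's inequality gives

$$\|\phi_{j-1}\|_j\le1+C/\Lambda. \tag{15}$$

Hence $\|\phi_j\|_j\le C$, and these bounds hold at every step.

For $t_{j-1}\le t\le t_j$ put

$$\mathcal A(t)=\nu^S\rho_jE_j\,e^{\lambda_j(t-t_{j-1})\phi_{j-1}},\qquad g(t)=\rho_je^{\lambda_j(t-t_j)}.$$

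Then $\mathcal A(t_j)=\rho_j\phi_j$, and both norms of $\mathcal A$ are $O(g)$. The same estimate holds with the exponent in the weight doubled. So, if $\Pi$ denotes the cutoff in $r$, both norms of $(1-\Pi)\mathcal A$ are $O(e^{-\Lambda^2}g)$.

Let $\psi$ be a smooth step that rises from 0 to 1 inside $(t_{j-1},t_{j-1}+1)$. We seed step $j$ by adding $\dot\psi\,\Pi\mathcal A$ to the equations for the two envelopes $A_{m(j,\pm1)}$. This term is $O(\nu^S)$. The initial amplitudes are those of $\varepsilon W$.

Let $Z$ be the list of level-$j$ envelopes, with each multiplied by $\rho_{n+1}/w_m$ in the last step. Its norm is the maximum over the list. Let $Z_0$ be the list with $\psi\Pi\mathcal A$ in the two seeded places and zero elsewhere.

**Lemma 3.** On $[t_{j-1},t_j]$ we have $\|Z-Z_0\|_j'\ll g(t)$. All envelopes of lower level have norm $\|A_m\|_j\lesssim\bar\rho_{j-1}$.

*Proof.* We use induction on $j$ and omit the subscript on the norms. At $t_{j-1}$, all amplitudes of level at least $j$ vanish, as do those with $r_j\ne0$. The others are $O(\bar\rho_{j-1})$. The pump $B=A_{e_{j-1}}$ obeys $\|B-\rho_{j-1}\phi_{j-1}\|\ll\rho_{j-1}$. These statements come from the previous step, or from the initial data when $j=1$.

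We work on the largest time interval on which three bounds hold:

- $\|Z-Z_0\|'\le g$;
- $\|B-\rho_{j-1}\phi_{j-1}\|\le\rho_{j-1}$;
- the lower-level norms exceed their initial values by at most $\rho_{j-1}$.

We improve all three, so that the interval extends to $t_j$. On it, Lemma 2 and Eq. (11) give $\|Z\|'\lesssim g$ and $\int\|\dot Z\|'dt\lesssim\rho_j$.

*Lower levels.* Apart from detuning and triad $j$, all terms in their equations are bounded by $\Lambda^C$ times the left side of Eq. (11). Over the time $S\Lambda/\lambda_j$ they cause changes $\ll\rho_{j-1}$. Detuning only rotates phases, and triad $j$ acts only on the pump.

*The pump.* Triad $j$ gives a source $\mathcal S$ that is bilinear in $Z$, with coefficients $O(|k_{j-1}|)$. Thus

$$\|\mathcal S\|'+\int\|\dot{\mathcal S}\|'dt\le\Lambda^C|k_{j-1}|\rho_j^2 .$$

The part of $\mathcal S$ with $r_j=0$ has norm at most $\|\mathcal S\|'/R_j$. It changes $B$ by at most $\Lambda^C\rho_j^2/(R_j\rho_{j-1})$.

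For $r_j\neq0$ we integrate by parts, using $\mathcal S(t_{j-1})=0$:

$$\left|\int_{t_{j-1}}^te^{-\mathrm i\Delta(t-t')}\mathcal S_r\,dt'\right|\le\frac2{|\Delta|}\int_{t_{j-1}}^t|\dot{\mathcal S}_r|\,dt'.$$

We use Eq. (14) and sum over $r$. The sum of $1/|r_j|$ costs one more factor $\Lambda$, so we again obtain $\Lambda^C\rho_j^2/(R_j\rho_{j-1})$. By Eq. (10) this is $\ll\rho_{j-1}$.

The detuning at $r_j=0$ causes a relative change $\ll1$. Therefore

$$\|B-\rho_{j-1}\phi_{j-1}\|\ll\rho_{j-1}. \tag{16}$$

*Level $j$.* Every monomial in these equations contains an amplitude of level $j$. The triad coefficient (7) equals its leading value up to a relative error $O(1/K_j+\zeta_*)$. Using $a_{-\mathbf m}=-\bar a_{\mathbf m}$ and Eqs. (8) and (16), we obtain

$$\dot A_{m(j,p)}=\lambda_j\,\Pi\big(\phi_{j-1}\overline{A_{m(j,-p)}}\big)+\text{seed}+\text{error}.$$

For the level-$(n+1)$ carriers in $\mathcal Z$, only the error and a phase rotation are present. By Lemma 2, Eq. (11) and the detuning bound, the error in $\dot Z$ has primed norm $\ll\lambda_j\|Z\|'$.

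The list $Z_0$ solves the same system with an error $O(e^{-\Lambda^2}\lambda_jg)$. By Eq. (15), for some $c>0$,

$$\tfrac{d}{dt}\|Z-Z_0\|'\le\lambda_j(1+C/\Lambda)\|Z-Z_0\|'+\nu^c\lambda_jg.$$

Since $\dot g=\lambda_jg$ and $\lambda_j(t_j-t_{j-1})=S\Lambda$, Gronwall's inequality gives $\|Z-Z_0\|'\lesssim\Lambda\nu^cg$. This improves the last of the three bounds. At $t=t_j$ it also supplies the hypotheses of the next step. ∎

## VIII. Overturning of the fluid

### The noise

We first show that the constructed fields form a disturbance in the sense of Sec. II. They are trigonometric polynomials on a torus of fixed dimension, with one angle for each carrier generator and each layer.

The residual in Eqs. (5) has four sources:

| Source | Size, up to powers of $\Lambda$ and a factor $1/\nu$ |
|---|---|
| Terms of order above $P$ | $(\eta_nD)^P$ |
| Cutoff in $m_{n+1}$ | $\eta_n^P$ |
| Cutoff in $r$ | $e^{-\Lambda^2}$ |
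| Seeds | $\nu^S$ |

Each derivative, in time or on the torus, costs at most a fixed power of $1/\nu$ that does not depend on $P$ or $S$. By taking $P$ and $S$ large we make the residual, and any prescribed number of its derivatives, smaller than any prescribed power of $\nu$. We call such quantities *negligible*.

In particular $J-1$ is negligible. Since $\xi$ is bounded, $X$ is a diffeomorphism of the plane. The induced map of the torus also has Jacobian $J$ and is homotopic to the identity, so it too is a diffeomorphism. Its derivatives and those of its inverse are bounded by fixed powers of $1/\nu$. Negligible functions of $y$ therefore become negligible quasiperiodic functions of $x=X$, also in the norm $|\cdot|_{(M)}$.

Nonzero wave vectors obey $|k|\gtrsim\nu$, so we can write $J-1=\nabla\cdot v$ with $v$ negligible. Define, as functions of $x$,

$$u=\dot X-J^{-1}(\nabla X)\dot v,\qquad b=\beta-\xi_2.$$

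By Liouville's formula and Piola's identity, the Eulerian divergence of $u$ is $(\dot J-\nabla\cdot\dot v)/J=0$.

The curl of $(\nabla X)^TQ$ is $\sum_i\{Q_i,X_i\}$, which is negligible. Hence, up to a negligible term,

$$(\nabla X)^TQ=-\nabla p+c(t),$$

where $p$ is a trigonometric polynomial and $c(t)$ is a constant vector.

Multiply this by the cofactor matrix of $\nabla X$ and average over $y$. That matrix has mean equal to the identity, and it turns $\nabla p$ into brackets of zero mean. So $c$ equals $\langle JQ\rangle$ up to a negligible term. Since $\langle Q\rangle=0$, the vector $c$ is negligible.

Finally, $\mathcal D$ differs negligibly from the Eulerian Laplacian. We conclude that $u,b,p$ solve Eqs. (2) exactly, with a negligible $F$.

The total time is $S\Lambda\sum1/\lambda_j\lesssim\Lambda/\varepsilon$. At $t=0$ only level zero is present. Lemma 2 with $j=0$ then gives $|U(0)-\varepsilon W|_{(M)}=O(\varepsilon^2D)$. Thus both conditions (3) hold.

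### The gradient

Let $\theta$ and $\theta'$ be the phases $k(m)\cdot y-\sigma(m)t$ of the last pair amplified. These wave vectors are linearly independent, so $(\theta,\theta')$ is uniformly distributed over space. The map $X$ preserves volume fractions up to $o(1)$.

For (E), the last pair has level $n$, and $\mathcal A=g(t)$. We have $\partial_xb=\{b,X_2\}/J$. Lower levels and higher orders contribute $O(\bar\rho_n|k_{n-1}|+\eta_n^2D)$, which is $\ll\rho_n|k_n|$. During the final time $1/\lambda_n$ we have $g\ge\rho_n/e$, and Lemma 3 gives

$$\partial_xb=2g\,|k_n|\cos^2\alpha_n\,[\sin\theta+\sin\theta'+o(1)].$$

Take $G=\rho_n|k_n|/\Lambda$. Then $|\partial_xb|\ge G$ in a fraction of the fluid that tends to one. Also $1/G\ll1/\lambda_n$, and $G\ge\nu^{q_2+\tau}\ge\nu^\delta\varepsilon^2/\nu$. This proves (E).

In the last step we use

$$\gamma_z=\frac{\{X_1,y_2+\beta\}}{J}=\frac{1+\partial_1\xi_1+\partial_2\beta+\{\xi_1,\beta\}}{J}.$$

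By Lemmas 2 and 3, $\nabla\beta=o(1)$, and only the seeded pair contributes a finite amount to $\nabla\xi$. During the final time $1/\lambda_{n+1}$,

$$\gamma_z=1+\mathcal A\,|k_{n+1}|\sin2\alpha_{n+1}\,(\sin\theta+\sin\theta')+o(1). \tag{17}$$

If $q<1/2$ there are no layers, and $\mathcal A|k_{n+1}|\ge H/e$ everywhere during this time. As $H$ increases, the fraction in which $\gamma_z<-1/\delta$ approaches $1/2$. Since $1/\lambda_{n+1}\to\infty$, this proves (D), and also (B) for $q<1/2$.

If $1/2\le q<1$, then at $t=t_{n+1}$ we have $\mathcal A|k_{n+1}|=H\phi_{n+1}$. Since $\phi_{n+1}(0)=1$ and $\|\phi_{n+1}\|_{n+1}\le C$,

$$|1-\phi_{n+1}(\vartheta)|\lesssim\Lambda^{n+1}\max_iR_i|\vartheta_i|.$$

We make $\vartheta_1,\dots,\vartheta_{n_0}$ vanish in turn, modulo $2\pi$, by moving $y$ through distances at most $2\pi/|\zeta_i|$. By Eq. (10), $R_i|\zeta_i|\ll|\zeta_{i+1}|$. Each move therefore changes the earlier quantities $R_i\vartheta_i$ by $\ll1$.

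A further move of length $O(1/|k_n|)$ makes $\sin\theta=\sin\theta'=-1$, and changes each $R_i\vartheta_i$ by $O(\zeta_*)$. At this point Eq. (17) gives

$$\gamma_z=1-2H\sin2\alpha_{n+1}+o(1).$$

Taking $H$ large proves (B) and completes the proof of the Theorem.

## IX. Conclusion

In this work we found the nonlinear thresholds of stably stratified fluid at rest under weak fluctuations. Up to factors $\mathrm{Ra}^{o(1)}$ there are three regimes.

| Range | Initial tilt | Largest possible effect |
|---|---|---|
| $L/l_d\gg\mathrm{Fl}$ | $\varepsilon\ll\mathrm{Ra}^{-1/2}$ | The gradient stays $O(\varepsilon)$ |
| $\mathrm{Fl}^2\ll L/l_d\ll\mathrm{Fl}$ | $\mathrm{Ra}^{-1/2}\ll\varepsilon\ll\mathrm{Ra}^{-1/4}$ | Local overturning; sustained bulk tilt $\varepsilon^2\mathrm{Ra}^{1/2}$ |
| $L/l_d\ll\mathrm{Fl}^2$ | $\varepsilon\gg\mathrm{Ra}^{-1/4}$ | Overturning of a finite fraction of the fluid |

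Thus the exponent proposed in [1] is correct for the fluid at rest, although the mechanism is resonance with an oscillating tilt. It marks the onset of overturning as well as of linear growth. The question left open there has a two-part answer. In the middle range, the energy balance stops the growth in the bulk at weak nonlinearity, but it does not stop it locally.

We have not determined constants or logarithms at the two thresholds. We also do not know whether the same exponents hold with no noise, with typical random noise, or in a fixed container, where the resonant wave vectors may not be available.

To indicate the scales, take $N=10^{-2}\,\mathrm{s}^{-1}$, $l_d=10$ m and a viscosity of $10^{-6}\,\mathrm{m^2/s}$. The dimensionless viscosity is then $10^{-6}$. Ignoring constants, the two thresholds correspond to tilts of $10^{-6}$ and $10^{-3}$, compared with $10^{-2}$ from the buoyancy Reynolds number. Our proof is asymptotic, so these numbers show only the separation of the three scales.
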